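\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{answer}{Answer}
\newtheorem*{main_theorem}{2-Dimensional Groups Everywhere Theorem~\ref{theorem:everywhere}}
\newtheorem*{threshold_theorem}{Threshold Theorem~\ref{theorem:threshold}}
\newtheorem*{tower_theorem}{Thin Tower Theorem~\ref{theorem:tower}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Con{\operatorname{Con}}
\def\Cdim{\operatorname{Confdim}}
\def\dist{\operatorname{dist}}
\def\D{\mathcal D}
\def\F{\mathcal F}
\def\LL{\mathcal L}
\def\W{\mathcal W}

\title{2-Dimensional Groups Everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

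\begin{abstract}
We determine which finitely generated groups embed quasi-isometrically in a random group. At any density $0<D<1/2$ they are exactly the hyperbolic groups whose boundary has dimension at most one. When there are about $n^K$ relators of length $n$, such a group embeds if its boundary has conformal dimension less than $2+K$, and does not if this dimension exceeds $2+K$. In particular, the fundamental group of every compact hyperbolic 3-manifold with nonempty geodesic boundary embeds quasi-isometrically in a random one-relator group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the oldest ways to understand a space is to ask what can be put inside it. Menger found a single curve containing every compact metric space of dimension one. Bonk and Schramm showed that real hyperbolic spaces contain every hyperbolic group, up to quasi-isometry. Universal spaces like these are either built for the purpose or extremely symmetric. A random group is neither, and one might expect it to contain only things as pliable as trees and planes.

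Calegari and Wilton \cite{CWi} upset this expectation by finding hyperbolic 3-manifolds in random groups. Their manifolds are tailored to the relators, and change when the relators do. We show that in coarse geometry no tailoring is needed: any hyperbolic group which is not excluded by its dimension is already there.

\subsection{Random groups}

Fix $k\ge2$ and put $q=2k-1$. A \emph{random group} $G$ has $k$ generators and $\ell$ relators, drawn independently and uniformly from the cyclically reduced words of length $n$. In the \emph{density model} $\ell=\lfloor q^{Dn}\rfloor$, where $0<D<1/2$ is fixed. In the \emph{polynomial model of degree $K\ge0$} we take $\ell=\lceil Cn^K\rceil$ for a fixed $C>0$; degree $0$ is the \emph{few relators model}. An event holds \emph{with overwhelming probability} if its probability tends to $1$ as $n\to\infty$.

In these models $G$ is infinite and hyperbolic, and its presentation is aspherical, with overwhelming probability \cite{Gromov,Ollivier04}. Its boundary $\partial G$ therefore has dimension at most one \cite{BM}. In the density model it is the Menger curve \cite{DGP}.

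\subsection{What a random group contains}

Calegari and Walker \cite{CWa} showed that random groups have quasiconvex surface subgroups. Calegari and Wilton \cite{CWi} added 3-manifolds with geodesic boundary, answering a question of Dahmani, and Calegari \cite{Calegari} added further reflection groups. All these subgroups vary with $n$. Indeed, as is observed in \cite{CWi}, a fixed non-free finitely presented group is not a subgroup of a random group at a given density once $n$ is large.

For undistorted copies of a fixed \emph{geometry} the situation is different. Hyperbolic planes are present by a theorem of Bonk and Kleiner \cite{BK}. Mackay \cite{Mackay12,Mackay16} and Frost \cite{Frost} found large copies of Gromov's \emph{round trees}, whose boundaries are products of a Cantor set with an interval. Since $\partial G$ is topologically universal among curves, one is led to ask how far this goes.

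\begin{question}
Which finitely generated groups embed quasi-isometrically in a random group?
\end{question}

A group $H$ which embeds is hyperbolic, and $\partial H$ embeds quasisymmetrically in $\partial G$. So $\dim\partial H\le1$, and $\Cdim\partial H\le\Cdim\partial G$. Here $\Cdim$ is the (Ahlfors regular) \emph{conformal dimension}. For a non-elementary group it is the infimum of the Assouad dimensions of the metrics quasisymmetric to a visual one \cite{MT}; for an elementary group we take it to be $0$.

\begin{answer}
These two dimensions are the only obstructions, apart possibly from one borderline value of the conformal dimension.
\end{answer}

Precisely, we prove:

\begin{main_theorem}
Fix $0<D<1/2$ and a finitely generated group $H$. If $H$ is hyperbolic and $\dim\partial H\le1$, then with overwhelming probability $H$ embeds quasi-isometrically in a random group at density $D$. Otherwise, with overwhelming probability, it does not.
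\end{main_theorem}

\begin{threshold_theorem}
Fix $K\ge0$ and a hyperbolic group $H$ with $\dim\partial H\le1$, and let $G$ be a random group in the polynomial model of degree $K$. With overwhelming probability, $H$ embeds quasi-isometrically in $G$ if $\Cdim\partial H<2+K$, and does not if $\Cdim\partial H>2+K$.
\end{threshold_theorem}

The negative statements are consequences of known results, in particular of Mackay's formula $\Cdim\partial G=2+K+o(1)$ \cite{Mackay16}. The positive statements are the subject of this paper. They say that conformal dimension, which is ordinarily used to prove that embeddings do not exist, here also tells us when they do.

\subsection{3-manifolds and other examples}

A space of conformal dimension less than $2$ has topological dimension at most $1$. So a random one-relator group contains a quasi-isometric copy of any given hyperbolic group of conformal dimension less than $2$. This includes every convex cocompact subgroup of $\operatorname{Isom}(\mathbb H^3)$ of infinite covolume. Thus \emph{all} hyperbolic 3-manifolds with nonempty geodesic boundary are everywhere.

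At positive density one obtains every hyperbolic group of cohomological dimension two, and the proof shows that Menger's theorem has a quasisymmetric counterpart for $\partial G$ (Corollary~\ref{corollary:menger}).

Our embeddings are not homomorphisms, and in general they cannot be made so, even after passing to finite index. There are infinite 2-dimensional hyperbolic groups with property (T) \cite{Zuk}. By our theorem they embed quasi-isometrically in random groups at density less than $1/6$. But those groups act properly on CAT(0) cube complexes \cite{OW}, and so have no infinite Kazhdan subgroup \cite{NR}.

\subsection{Plan of the paper}

In \S\ref{section:towers} we introduce \emph{towers}. A $P$-tower is an inverse sequence of graphs in which each edge lies over one $P$th of an edge below. Its \emph{width} is the largest number of points lying over a single point, and its \emph{telescope} is the mapping telescope of the sequence. In \S\ref{section:thin} we prove:

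\begin{tower_theorem}
Let $Z$ be $\alpha$-admissible. There is $\Delta$ such that, for every $\gamma>\alpha-1$ and all sufficiently large $P$, there is a $P$-tower of valence at most $\Delta$ and width at most $P^\gamma$ in whose telescopes $\Con(Z)$ embeds quasi-isometrically.
\end{tower_theorem}

Here $Z$ stands for $\partial H$, the number $\alpha$ bounds its Assouad dimension, and the cone $\Con(Z)$ stands for $H$. The tower is read off from a single function $Z\to\mathbb R$, in the way that Cheeger and Kleiner \cite{CK} obtain inverse limits of graphs from Lipschitz light maps. The main point is to make \emph{all} level sets of this function as small as the exponent $\alpha-1$ permits. We do this with a random function, using a moment estimate modeled on Berman's local nondeterminism \cite{Berman}.

In \S\ref{section:labeling} we build the telescope out of relators. Each relator is laid down with a very short bottom and a very long top, so $P$ is comparable to $n$. There are about $n^{1+K}$ ways to lay a relator on a given bottom, which allows for width almost $n^{1+K}$. Comparing exponents gives the threshold $\alpha-1=1+K$. This count is the one behind Mackay's round trees. The new difficulty is that the sheets of a tower branch and rejoin in an arbitrary pattern, so that we must solve a disjoint paths problem at every level. We solve it with random paths and the Local Lemma, a method familiar from routing in expanders \cite{BFU}.

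In \S\ref{section:undistorted} we show that the labeled telescope is undistorted. In \S\ref{section:density} we show that it stays undistorted when exponentially many further relators are added. The strategy there is that of \cite{CWa,CWi}: the object already built carries too few words for independent relators to interfere with it.

\section{Towers}\label{section:towers}

\subsection{Cones}

We first replace a hyperbolic group by a graph built from its boundary.

\begin{definition}
Let $\alpha\ge1$. A nonempty compact metric space $Z$ of diameter at most $1$ is \emph{$\alpha$-admissible} if there is $C_0\ge1$ such that:
\begin{enumerate}
\item[(Z1)] for $0<r\le R$, a ball of radius $R$ contains at most $C_0(R/r)^\alpha$ points at mutual distance at least $r$; and
\item[(Z2)] for each $r>0$, the space $Z$ is covered by two families of sets of diameter at most $C_0r$, such that distinct members of the same family are more than $r$ apart.
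\end{enumerate}
\end{definition}

Condition (Z1) holds if the Assouad dimension is less than $\alpha$. Condition (Z2) says that the Nagata (or capacity) dimension is at most $1$.

Given $0<\rho<1$, let $\Con(Z)$ be the graph with vertex set $Z\times\{1,2,\dots\}$ in which $(z,j)$ and $(z',j')$ are joined when $|j-j'|\le1$ and $d(z,z')\le\rho^{\min(j,j')-1}$. For every $\rho$ this graph is quasi-isometric to the hyperbolic cone of \cite{BS}, whose boundary is $Z$.

\begin{proposition}\label{proposition:cone}
Let $H$ be a non-elementary hyperbolic group with $\dim\partial H\le1$, and let $\alpha\ge1$ exceed $\Cdim\partial H$. Then $H$ is quasi-isometric to $\Con(Z)$ for some $\alpha$-admissible $Z$.
\end{proposition}
\begin{proof}
Let $Z$ be $\partial H$ with a metric of Assouad dimension less than $\alpha$, quasisymmetric to a visual metric, and scaled to have diameter $1$. Since $\partial H$ is uniformly perfect, the change of metric is a power quasisymmetry, so $H$ is quasi-isometric to $\Con(Z)$ by \cite[Theorems 7.4 and 8.2]{BS}. In a visual metric the Nagata dimension of $\partial H$ equals its topological dimension \cite{BL}, and Nagata dimension is a quasisymmetry invariant \cite{LS}. This gives (Z2).
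\end{proof}

\subsection{Towers and telescopes}

\begin{definition}
Let $P\ge2$ be an integer. A \emph{$P$-tower} is a sequence of finite simplicial graphs $\Gamma_1,\Gamma_2,\dots$, where $\Gamma_1$ is a single edge, together with maps $\pi:\Gamma_{j+1}\to\Gamma_j$. When each edge of $\Gamma_j$ is cut into $P$ equal segments, $\pi$ is required to be simplicial and to collapse no edge. The \emph{valence} of the tower is the supremum of the valences of the $\Gamma_j$. Its \emph{width} is the supremum of the cardinalities of the fibers of $\pi$.
\end{definition}

Fix an integer $A\ge2$. Let $S_j$ be $\Gamma_j$ with each edge cut into $A$ parts, and let $T_j$ be $\Gamma_j$ with each edge cut into $AP$ parts. Then $\pi:S_{j+1}\to T_j$ is simplicial. To start things off, let $T_0$ be a path with $A$ edges, let $\pi:S_1\to T_0$ be an isomorphism, and let $S_0$ be empty.

The \emph{telescope} $Y$ is the graph made of the $T_j$, whose edges are called \emph{horizontal}, together with a \emph{vertical} edge running up from $\pi(y)$ to $y$ for each vertex $y$ of each $S_{j+1}$. Every edge of $S_{j+1}$ determines a cycle in $Y$, called a \emph{face}. It consists of a \emph{top} (the given edge, which is a path of $P$ edges in $T_{j+1}$), a \emph{bottom} (its image, a single edge of $T_j$), and two vertical \emph{sides}. Filling in the faces gives a union of mapping cylinders over the path $T_0$. So $Y$ is connected, and the faces normally generate its fundamental group.

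We shall twice use the Lov\'asz Local Lemma \cite{AS} in the following form. \emph{Consider finitely many events, each determined by some of a finite set of independent variables. Suppose that for each event, the probabilities of the events sharing a variable with it (itself included) sum to at most $1/4$. Then with positive probability none of them occurs.}

\section{The Thin Tower Theorem}\label{section:thin}

Throughout this section $Z$ is $\alpha$-admissible, $0<\eta<1$ is fixed, and $P$ is large. The letter $C$ denotes constants independent of $P$ and $j$. Put
$$\lambda_j=P^{1-j},\qquad \rho=P^{-1-\eta},\qquad \sigma_j=\rho^{j-1},\qquad \Lambda=3C_0+2 .$$
At level $j$ we view $Z$ at scale $\sigma_j$ and the real line at scale $\lambda_j$. A \emph{$\sigma$-chain} is a finite sequence with steps of length at most $\sigma$. The \emph{$\sigma$-components} of a set are its maximal subsets connected by such chains.

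\subsection{The height function}

\begin{lemma}[Height function]\label{lemma:height}
For large $P$ there is $u:Z\to(0,1)$ with the following properties for all $j\ge1$.
\begin{enumerate}
\item If $d(z,z')\le\sigma_{j+1}$ then $|u(z)-u(z')|<\lambda_j/2$.
\item If $J$ is an interval of length $2\lambda_j$, each $\sigma_j$-component of $u^{-1}(J)$ has diameter at most $\Lambda\sigma_j$.
\item If $J$ is an interval of length $2\lambda_{j+1}$, a subset of $u^{-1}(J)$ of diameter at most $\Lambda\sigma_j$ whose points are more than $\sigma_{j+1}$ apart has at most $F:=P^{\alpha-1+(\alpha+1)\eta}$ points.
\end{enumerate}
\end{lemma}
\begin{proof}
We shall take
$$u=\tfrac14+\sum_{j\ge1}\lambda_j(10\psi_j+\chi_j),$$
where the $\psi_j$ are responsible for (2) and the $\chi_j$ for (3).

Let $\psi_1=0$. For $j\ge2$ apply (Z2) with $r=3\sigma_j$, let $W_j$ be the union of the first family, and put $\psi_j(z)=\min(1,\dist(z,W_j)/\sigma_j)$.

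Let $m=\lceil\log_2P\rceil$. For $0\le i\le m$ choose a maximal $2^{-i}\sigma_j$-separated set $N_i\subset Z$, and for $x\in N_i$ put
$$e_{i,x}(z)=\max\big(0,\;2^{1-i}-d(z,x)/\sigma_j\big).$$
For each $i$, at most $C_1:=2^\alpha C_0$ of these functions are nonzero at any one point. Let
$$\chi_j=\frac1{16C_1}\sum_{i,x}\xi_{i,x}\,e_{i,x},$$
with coefficients $\xi_{i,x}\in[0,1]$ to be chosen later. Whatever the choice, $0\le\chi_j\le1/4$, and $\chi_j$ has Lipschitz constant at most $(m+1)/\sigma_j$.

\smallskip\noindent\emph{Step 1: oscillation.} Let $u_j$ be the sum up to the $j$th term, with $u_0=1/4$. For large $P$ we have $0<u<1$ and
\begin{equation}\label{equation:tail}
0\le u-u_j\le11\lambda_{j+1}.
\end{equation}
The ratios $\lambda_j/\sigma_j$ grow by a factor $P^\eta\ge2$ at each step. So $u_j$ has Lipschitz constant at most $2(m+11)\lambda_j/\sigma_j$. Since $\lambda_j\sigma_{j+1}/\sigma_j=P^{-\eta}\lambda_{j+1}$, it follows for large $P$ that
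\begin{equation}\label{equation:osc}
u_j\text{ varies by at most }\lambda_{j+1}\text{ on sets of diameter at most }(2\Lambda+4)\sigma_{j+1}.
\end{equation}
Together, \eqref{equation:tail} and \eqref{equation:osc} give (1).

\smallskip\noindent\emph{Step 2: components.} For $j=1$, (2) is trivial. Let $j\ge2$. A $\sigma_j$-chain on which $\psi_j<1$ stays within $\sigma_j$ of a single member of the first family. A $\sigma_j$-chain on which $\psi_j>0$ stays in a single member of the second. In both cases its diameter is at most $\Lambda\sigma_j$.

If (2) fails, then $u^{-1}(J)$ contains a $\sigma_j$-chain with diameter in $(\Lambda\sigma_j,(\Lambda+1)\sigma_j]$. This chain has a point where $\psi_j=0$ and a point where $\psi_j=1$. By \eqref{equation:tail} and \eqref{equation:osc}, the values of $u$ at these points differ by at least
$$10\lambda_j-\lambda_j-\lambda_j/4-11\lambda_{j+1}>2\lambda_j,$$
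a contradiction.

\smallskip\noindent\emph{Step 3: choosing the coefficients.} Suppose $u_{j-1}$ has been chosen, and take the coefficients of $\chi_j$ independent and uniform in $[0,1]$. Fix a maximal $(\sigma_{j+1}/2)$-separated set $N\subset Z$. Let $B$ be a ball of radius $(\Lambda+2)\sigma_j$ centered in $N_0$, and let $I$ be an interval of length $20\lambda_{j+1}$ with endpoints in $\lambda_{j+1}\mathbb Z$. Put
$$X_{B,I}=\#\{z\in N\cap B:\ u_j(z)\in I\}.$$
It suffices to arrange that $X_{B,I}\le F$ for all $B$ and $I$. For given a set as in (3), move each of its points to a point of $N$ less than $\sigma_{j+1}/2$ away. The resulting points are distinct and lie in one ball $B$. By \eqref{equation:tail} and \eqref{equation:osc}, their $u_j$-values lie in one interval $I$.

We estimate the moments of $X_{B,I}$. Given $z_1,\dots,z_\kappa\in N\cap B$, put $d_1=1$ and
$$d_\nu=\min\big(1,\;\dist(z_\nu,\{z_1,\dots,z_{\nu-1}\})/\sigma_j\big).$$
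We claim that
\begin{equation}\label{equation:joint}
\Pr\big(u_j(z_\nu)\in I\text{ for all }\nu\big)\le\prod_\nu\min\Big(1,\frac{C}{Pd_\nu}\Big).
\end{equation}
Take $C\ge3$, and consider only the indices $\nu$ with $Pd_\nu>C$. For each of them let $i\le m$ be least with $3\cdot2^{-i}\le d_\nu$, and choose $x\in N_i$ less than $2^{-i}\sigma_j$ from $z_\nu$. The function $e_{i,x}$ is at least $d_\nu/6$ at $z_\nu$, and vanishes at $z_1,\dots,z_{\nu-1}$. In particular different indices select different coefficients. Condition on all the unselected coefficients. The values $u_j(z_\nu)$ are then a triangular affine function of the selected ones, with diagonal entries at least $\lambda_jd_\nu/96C_1$. Comparing volumes gives \eqref{equation:joint}, for $C=1920\,C_1$.

Now fix $z'$, and sum $\min(1,C/Pd)$ over $z\in N\cap B$, where $d=\min(1,d(z,z')/\sigma_j)$. By (Z1), and because $\alpha\ge1$, the points with $2^{-i-1}\le d\le2^{-i}$ contribute at most
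$$C(2^{-i}/\rho)^\alpha\,2^i/P\le C\rho^{-\alpha}/P$$
for each $0\le i<m$. The points with $d<2^{-m}$ contribute at most $C(2^{-m}/\rho)^\alpha\le C\rho^{-\alpha}/P$. Summing \eqref{equation:joint} over $z_\kappa$, then over $z_{\kappa-1}$, and so on, we find
$$\mathbb E\,X_{B,I}^\kappa\le(C\kappa m\rho^{-\alpha}/P)^\kappa .$$
Since $F=P^\eta\rho^{-\alpha}/P$, Markov's inequality with $\kappa=\lceil3/\eta\rceil$ gives $\Pr(X_{B,I}>F)\le P^{-2}$ for large $P$.

By \eqref{equation:osc}, the possible values of $u_j$ on $B$ lie in a fixed interval of length $12\lambda_j$. So for each $B$ only $O(P)$ intervals $I$ matter. Moreover $X_{B,I}$ depends only on coefficients $\xi_{i,x}$ with $x$ within $2\sigma_j$ of $B$, so each ball shares variables with boundedly many others. The Local Lemma now provides the required coefficients.
\end{proof}

\subsection{Nerves}

\begin{theorem}[Thin Tower Theorem]\label{theorem:tower}
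Let $Z$ be $\alpha$-admissible. There is $\Delta$ such that, for every $\gamma>\alpha-1$ and all sufficiently large $P$, there is a $P$-tower of valence at most $\Delta$ and width at most $P^\gamma$ in whose telescopes $\Con(Z)$ embeds quasi-isometrically.
\end{theorem}
\begin{proof}
Choose $\eta$ with $\alpha-1+(\alpha+1)\eta<\gamma$, and let $u$ be as in Lemma~\ref{lemma:height}. A vertex of $\Gamma_j$ is a pair $(i,U)$, where $i\in\mathbb Z$ and $U$ is a $\sigma_j$-component of the preimage under $u$ of the open interval $((i-1)\lambda_j,(i+1)\lambda_j)$. Join $(i,U)$ to $(i+1,U')$ when $U\cap U'\ne\varnothing$. This is a finite simplicial graph, and $\Gamma_1$ is a single edge. The neighbors of $(i,U)$ with a given index meet $U$ in sets which are more than $\sigma_j$ apart. So the valence is at most $\Delta:=2C_0\Lambda^\alpha$.

Let $(i',V)$ be a vertex of $\Gamma_{j+1}$, and write $i'=iP+h$ with $0\le h<P$. The set $V$ is connected by $\sigma_j$-chains, so it lies in $U$ for a unique vertex $(i,U)$ of $\Gamma_j$. If $h=0$, let $\pi$ send $(i',V)$ to that vertex. If $h>0$, then $V$ also lies in $U'$ for a unique vertex $(i+1,U')$, and we send $(i',V)$ to the $h$th division point of the edge from $(i,U)$ to $(i+1,U')$. Intersecting sets $V$ determine the same components, so adjacent vertices go to adjacent division points. Thus we have a $P$-tower.

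The vertices lying over one point are distinct $\sigma_{j+1}$-components of one preimage, and they lie in a set of diameter at most $\Lambda\sigma_j$. By Lemma~\ref{lemma:height}(3) there are at most $F$ of them. Hence the width is at most $\Delta F\le P^\gamma$.

Let $Y$ be a telescope. Define $\Phi:\Con(Z)\to Y$ by sending $(z,j)$ to any vertex $(i,U)$ of $\Gamma_j$ with $z\in U$. Two possible choices are equal or adjacent in $\Gamma_j$. By the definition of $\pi$, the points $\Phi(z,j)$ and $\Phi(z,j+1)$ are a bounded distance apart. If $d(z,z')\le\sigma_{j+1}$, then by Lemma~\ref{lemma:height}(1) some vertex of $\Gamma_j$ contains both $z$ and $z'$; at level $1$ every vertex contains all of $Z$. It follows that $\Phi$ is Lipschitz.

In the other direction, let $\Psi$ send a vertex of $T_j$ to $(z,j)$, where $z$ is a point of $U$ for a nearest vertex $(i,U)$ of $\Gamma_j$; on $T_0$ let $\Psi$ be constant. Adjacent vertices of $Y$ go to pairs $(z,j)$ and $(z',j')$ with $|j-j'|\le1$ and $d(z,z')\le C\sigma_{\min(j,j')}$. Such pairs are a bounded distance apart in $\Con(Z)$, as one sees by descending a level. So $\Psi$ is Lipschitz, and for the same reason $\Psi\Phi$ is at bounded distance from the identity. Therefore $\Phi$ is a quasi-isometric embedding.
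\end{proof}

\section{Labeling the telescope}\label{section:labeling}

In this section and the next, $G_0$ is a random group in the polynomial model of degree $K$, with set of relators $R_0$. We fix $\Delta\ge2$ and positive constants $\beta,\tau,\delta$ with
\begin{equation}\label{equation:constants}
\beta\ge2\delta,\qquad\tau\ge\beta+\delta,\qquad1+K\ge2\tau-\beta+2\delta .
\end{equation}
Our aim is to label the telescope of any tower of valence at most $\Delta$ and width at most $n^{\beta-\delta}$ so that every face reads a relator.

\subsection{Addresses and windows}

Choose an integer $c$ with $q^c\ge\Delta$, and let $s=2c+1$. Choose an integer $t=\tau\log_qn+O(1)$ with $2t\equiv n\pmod s$. Put
$$P=\frac{n-2t}{s}-1,\qquad A=\lceil\beta/\delta\rceil+2,\qquad V=\lceil n^\beta\rceil .$$
Horizontal edges will have length $s$ and vertical edges length $t$, so that every face has length $Ps+s+2t=n$.

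Let $a$ and $b$ be two of the generators. We need four kinds of reduced words.
\begin{itemize}
\item A \emph{block} is any reduced word of length $s$.
\item A \emph{port} has length $c$ and does not begin with $a^{-1}$. There are $q^c\ge\Delta$ ports.
\item A \emph{stem} has length $2$ and ends with $b^{\pm1}$.
\item An \emph{address} is one of a fixed set of $V$ words of length $t-2$ which begin with $a$ and end with $aa$. There are enough such words because $\tau>\beta$.
\end{itemize}
A \emph{type} is a tuple $(\phi,\theta,B,\theta',\phi')$ of a port, a stem, a block, a stem and a port, such that $\theta^{-1}B\theta'$ is reduced. The number of types is bounded. A type and two addresses $x,x'$ determine a \emph{window}
$$\phi^{-1}\,x^{-1}\theta^{-1}\,B\,\theta'x'\,\phi'.$$
This is a reduced word of length $L:=2c+2t+s$, from which the type and addresses can be recovered. It describes the bottom $B$ of a face, its sides $\theta x$ and $\theta'x'$, and the first $c$ letters at each end of its top.

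Given sets of words $\W_1,\dots,\W_A$ and a sequence of $A$ types, a \emph{route} is a sequence of addresses $x_0,\dots,x_A$ such that, for each $i$, the window determined by the $i$th type and $x_{i-1},x_i$ lies in $\W_i$.

\begin{lemma}[Many routes]\label{lemma:routes}
With overwhelming probability there are sets $\W_1,\dots,\W_A$ of subwords of relators in $R_0$, and a number $g\ge n^\delta$, such that:
\begin{enumerate}
\item for each $i$ and each type, any choice of one address can be completed to a window in $\W_i$ by at most $2g$ choices of the other; and
\item for each sequence of types, any two addresses $x_0,x_A$ are joined by at least $g^A/2V$ routes.
\end{enumerate}
\end{lemma}
\begin{proof}
In each relator mark $\lfloor(n-1)/(L+1)\rfloor$ disjoint slots of length $L$. Let each slot be preceded by one spare letter, and leave the last letter of the relator unmarked. Condition on everything before the spare letter of a slot. In a random reduced word, a prescribed word of length $L$ then fills the slot with probability at least $(1-1/q)q^{-L}$. After that, the whole word turns out cyclically reduced with probability at least $1-1/q$. So in a random relator the prescribed word fills the slot with probability at least $q^{-L}/3$.

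By discarding the contents of slots with suitable probabilities, we therefore obtain independent trials, each of which yields any given reduced word of length $L$ with probability exactly $q^{-L}/3$, and otherwise yields nothing. Divide the trials into $A$ groups of size $M=n^{1+K+o(1)}$. From each group use a Poisson number of trials, with mean $M/2$; with overwhelming probability this does not exceed $M$. Let $\W_i$ be the set of words obtained from the $i$th group. Up to an event of vanishing probability, the $\W_i$ are independent, and each contains each word independently with probability $p=1-\exp(-Mq^{-L}/6)$.

Put $g=pV$. Since $q^L=O(n^{2\tau})$, \eqref{equation:constants} gives
$$g\ge\min\big(n^\beta/2,\;n^{1+K-2\tau+\beta-o(1)}\big)\ge n^\delta .$$
In particular $g^{A-1}\ge V$. By Chernoff's inequality, each instance of (1) fails with probability at most $e^{-g/3}$.

For (2), the expected number of routes is $\mu=V^{A-1}p^A=g^A/V\ge g$. Janson's inequality \cite[Theorem 2.14]{JLR} bounds the probability that there are fewer than $\mu/2$ by $\exp(-\mu^2/8\Sigma)$. Here $\Sigma$ is the sum, over ordered pairs of potential routes having a step in common, of the probability that both are present.

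Fix the first route of a pair. If the second is different, its unshared steps form $h\ge1$ maximal runs, of total length at most $A-1$, with endpoints on the first route. For a given pattern of runs, the expected number of ways to fill them in is at most $g^{A-1}/V^h\le\mu/g$. Hence $\Sigma\le\mu(1+2^A\mu/g)$, and so $\mu^2/\Sigma\ge g/(2^A+1)$.

There are only polynomially many instances of (1) and (2), so all of them hold with overwhelming probability.
\end{proof}

\subsection{Routing}

Fix sets $\W_i$ as in the lemma. For each window in their union, fix one occurrence of it in a relator.

\begin{proposition}[Labeling]\label{proposition:labeling}
Let $n$ be large, and let $Y$ be the telescope of a $P$-tower of valence at most $\Delta$ and width at most $n^{\beta-\delta}$. The edges of $Y$ can be labeled so that the following hold.
\begin{enumerate}
\item Horizontal edges are labeled by blocks, and the label of $T_0$ is reduced. The tops issuing from a vertex of $S_j$ begin with distinct ports.
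\item Each vertex $y$ has a stem $\theta(y)$, whose first letter begins the outgoing label of no horizontal edge at $y$. If $y$ is a vertex of $S_j$ then $\theta(y)=a^{-1}b$.
\item The edges going up from $y$ are labeled $\theta(y)x$, for distinct addresses $x$.
\item Each face reads a relator in $R_0$, and at most $O(V^2)$ different cyclic words are read by faces.
\end{enumerate}
\end{proposition}
\begin{proof}
Label $T_0$ by any reduced word, and suppose that everything up to $T_j$ has been labeled. We can choose the stems on $T_j$ as in (2). Indeed, no port begins with $a^{-1}$, and a vertex outside $S_j$ meets at most two horizontal edges, whereas there are at least four letters.

At each vertex of $S_{j+1}$, assign distinct ports to the incident edges. Every edge of $S_{j+1}$ now has a type, made of its two ports, the label of its image under $\pi$, and the stems at the ends of that image. An edge of $\Gamma_{j+1}$ consists of $A$ edges of $S_{j+1}$, and so has a sequence of $A$ types.

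It remains to give an address to every vertex of $S_{j+1}$, so that along each edge of $\Gamma_{j+1}$ we see a route, and vertices with the same image under $\pi$ get different addresses. Once this is done, the vertical edges are labeled as in (3). Each new face then has a window. We label its top by the rest of the relator containing the chosen occurrence of this window, together with the two ports. This proves (1)--(4) at the next level.

Give the vertices of $\Gamma_{j+1}$ independent uniform addresses. Then, using one further independent variable for each edge, choose a uniformly random route between the addresses of its ends. Let $x_0,\dots,x_A$ be the route on some edge, and fix $0<i<A$ and an address $x$.

By Lemma~\ref{lemma:routes}(2), each particular route is chosen with probability at most $2/Vg^A$. By Lemma~\ref{lemma:routes}(1), at most $(2g)^A$ routes have $x_i=x$, and at most $(2g)^{A-1}$ of these have a prescribed value of $x_0$. So
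\begin{equation}\label{equation:load}
\Pr(x_i=x)\le 2^{A+1}/V,\qquad\Pr(x_i=x\mid x_0)\le2^A/g,
\end{equation}
and the second bound also holds with $x_A$ in place of $x_0$.

A \emph{collision} is the event that two given vertices of $S_{j+1}$ with the same image get the same address. There are three cases.
\begin{itemize}
\item Both are vertices of $\Gamma_{j+1}$. The probability is $1/V$.
\item They are interior to disjoint edges of $\Gamma_{j+1}$. By \eqref{equation:load} the probability is at most $2^{A+1}/V$.
\item They are interior to edges with a common endpoint. Since $\Gamma_{j+1}$ is simplicial, the other endpoints differ. Conditioning on one of the two routes and using \eqref{equation:load}, the probability is at most $2^A/g$.
\end{itemize}
A collision involves at most six variables. Each variable is involved in $O(n^{\beta-\delta})$ collisions of the first two kinds, and in $O(1)$ of the third. Their total probability is $O(n^{\beta-\delta}/V+1/g)=O(n^{-\delta})$, uniformly in $j$. By the Local Lemma all collisions can be avoided.
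\end{proof}

Since the faces normally generate $\pi_1(Y)$, the labels define a Lipschitz map from $Y$ to the Cayley graph of $G_0$.

\section{Undistortion}\label{section:undistorted}

Give the edges of $Y$ the lengths of their labels. For an edge path $\gamma$, let $w(\gamma)$ be the free reduction of its label. We show that if $\gamma$ is a geodesic of $Y$, then $w(\gamma)$ is long and cannot be shortened much in $G_0$.

\subsection{Geodesics in the telescope}

\begin{lemma}[Bounded cancellation]\label{lemma:cancellation}
If $\gamma$ does not backtrack, each of its edges contributes at least one letter to $w(\gamma)$. Hence $|w(\gamma)|\ge|\gamma|/t$. If two such paths leave a vertex by different edges, their reduced labels have a common prefix of length less than $t$.
\end{lemma}
\begin{proof}
Compare the outgoing labels of two edges at a vertex, using Proposition~\ref{proposition:labeling}, and recalling that a downward label begins with $a^{-1}a^{-1}$.
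\begin{itemize}
\item Two horizontal edges share fewer than $c$ letters.
\item A horizontal and a vertical edge share none.
\item An upward and a downward edge share one.
\item Two upward edges share at most $t-3$, since their addresses are distinct and both end in $aa$.
\end{itemize}
So a horizontal edge loses at most $2c-2<s$ letters to its neighbors, and a vertical edge loses at most $t-2$. This proves the first claim. The last follows by applying it to the concatenation of one path with the reverse of the other.
\end{proof}

Now let $\gamma$ be a geodesic. It follows any face for length at most $n/2$, so it never traverses a whole top. Call a maximal subpath of $\gamma$ lying in a single top, or in $T_0$, a \emph{run}. Each horizontal subpath of $\gamma$ consists of at most two runs.

An ascending edge ends at a vertex of some $S_j$. To descend next, $\gamma$ would have to backtrack, or else traverse a whole top. So all descents come before all ascents, and $\gamma$ turns from one upward edge to another at most once. Consequently:
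\begin{equation}\label{equation:survive}
\text{all but two vertical edges of $\gamma$ lose at most one letter at each end.}
\end{equation}
Each such edge contributes to $w(\gamma)$ a \emph{shortened address}, by which we mean an address with its last letter deleted, or the inverse of such a word.

\subsection{Small cancellation}

Let $L_0=\lceil(\log n)^2\rceil$.

\begin{lemma}\label{lemma:generic}
With overwhelming probability:
\begin{enumerate}
\item no word of length $L_0$ occurs twice among the cyclic words $r^{\pm1}$, $r\in R_0$; and
\item no such cyclic word contains $n^{1-\delta/2}$ disjoint shortened addresses.
\end{enumerate}
\end{lemma}
\begin{proof}
In a random reduced word each letter takes a prescribed value with probability at most $1/q$, given the earlier ones. Conditioning on being cyclically reduced costs a factor of at most $2$.

Two occurrences as in (1) determine at least $L_0/2$ letters from earlier ones, and there are polynomially many pairs of positions. This proves (1). For (2), put $h=\lceil n^{1-\delta/2}\rceil$. The probability of failure for one relator is at most
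$$2\binom nh\big(2Vq^{3-t}\big)^h\le2\big(O(n^{-\delta/2})\big)^h,$$
because $\tau\ge\beta+\delta$.
\end{proof}

We assume from now on that these conclusions hold and that $n$ is large. In particular $R_0$ satisfies $C'(1/100)$.

\begin{lemma}[No long overlap]\label{lemma:overlap}
If $\gamma$ is a geodesic in $Y$, any common subword $v$ of $w(\gamma)$ and a cyclic word $r^{\pm1}$, $r\in R_0$, has length at most $0.6n$.
\end{lemma}
\begin{proof}
Suppose first that some run contributes at least $L_0$ letters to $v$. Since $T_0$ has bounded length, this run lies in the top of a face $f$. By Lemma~\ref{lemma:generic}(1), the occurrence of $v$ in $r^{\pm1}$ is aligned with the relator read by $f$. In other words, if we lift $\gamma$ to the Cayley tree of the free group, then $v$ lies on the line which winds around $f$.

Let $\gamma_f$ be the maximal subpath of $\gamma$ which contains the run and follows $f$. It has length at most $n/2$. By Lemma~\ref{lemma:cancellation}, the reduced labels of the two remaining parts of $\gamma$ each meet this line in a segment of length less than $t$. So $|v|\le n/2+2t\le0.6n$.

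Otherwise every run contributes fewer than $L_0$ letters. By \eqref{equation:survive}, $v$ then contains at least $|v|/(t+2L_0)-O(1)$ disjoint shortened addresses. If $|v|>0.6n$, this contradicts Lemma~\ref{lemma:generic}(2).
\end{proof}

Write $|v|_{G_0}$ for the length of a shortest word equal to $v$ in $G_0$.

\begin{proposition}\label{proposition:undistorted}
If $\gamma$ is a geodesic in $Y$, every subword $v$ of $w(\gamma)$ satisfies $|v|_{G_0}\ge|v|/2$. Hence $Y$ embeds quasi-isometrically in $G_0$.
\end{proposition}
\begin{proof}
Take a reduced van Kampen diagram between $v$ and a geodesic word $v'$. By \cite[Theorem 9.4]{MW}, a reduced $C(6)$ diagram is a point, a single cell, or a ladder with a spur or shell at each end, or else it has at least three spurs and shells. Here a shell is a cell whose boundary consists of an exterior arc and at most three pieces.

The exterior arc of a shell has length at least $0.97n$. It cannot lie in $v'$, and by Lemma~\ref{lemma:overlap} it cannot lie in $v$. So every spur or shell contains one of the two endpoints of $v$, and the diagram is a (possibly degenerate) ladder running from one endpoint to the other. Each cell meets other cells in at most two pieces and meets $v$ in an arc of length at most $0.6n$. It therefore meets $v'$ in length at least $0.38n$. Edges on no cell are common to $v$ and $v'$. Thus $|v'|\ge|v|/2$.

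The last assertion follows from Lemma~\ref{lemma:cancellation}.
\end{proof}

\section{2-Dimensional Groups Everywhere}\label{section:density}

Now let $G$ be a random group at density $D<1/2$. Call its first $\lceil n^K\rceil$ relators \emph{old} and the others \emph{new}. The old relators define a group $G_0$, in which we construct $Y$ as above. The new relators are independent of this construction. We show that they do not distort $Y$, provided $\tau$ is large.

\subsection{Few words}

Let $\LL$ be the set of words of length at most $n$ which are subwords either of $w(\gamma)$ for a geodesic $\gamma$ in $Y$, or of an old cyclic relator or its inverse.

\begin{lemma}\label{lemma:few}
For large $n$ we have $|\LL|\le q^{\epsilon n}$, where $\epsilon=(6\beta+10)/\tau$.
\end{lemma}
\begin{proof}
Call a word \emph{basic} if it, or its inverse, is a subword of the label of a face, of a vertical edge, or of $T_0$. By Proposition~\ref{proposition:labeling} there are at most $n^{2\beta+3}$ basic words. By \eqref{equation:survive}, a subword of $w(\gamma)$ of length at most $n$ meets at most $n/(t-2)+O(1)$ vertical edges, with at most two runs between consecutive ones. So it is a product of at most $3n/(t-2)+O(1)$ basic words. There are at most $q^{(6\beta+9+o(1))n/\tau}$ such products. The old relators have only polynomially many subwords.
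\end{proof}

The next lemma is the standard count of degrees of freedom from \cite{Gromov,Ollivier04}, with some boundary labels prescribed.

Fix an integer $N$. A \emph{pattern} consists of at most $N$ based oriented polygons of perimeter $n$, each carrying an index, and a family of boundary arcs with disjoint interiors. At most $N$ pairs of these arcs are glued together, and the remaining arcs, at most $N$ in number, are labeled by words in $\LL$. We require that no edge is glued to an edge in the same position on a polygon with the same index. The pattern is \emph{realized} if distinct new relators can be assigned to the distinct indices consistently with the gluings and labels.

\begin{lemma}\label{lemma:patterns}
With overwhelming probability, every realized pattern with $f$ polygons, $I$ glued pairs of edges and $B$ labeled edges satisfies
$$I+B\le\big(D+(N+1)\epsilon\big)nf .$$
\end{lemma}
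\begin{proof}
Condition on the old relators and on $Y$. There are at most $n^{O(1)}q^{N\epsilon n}$ patterns. In a given pattern, number the indices so that their multiplicities satisfy $\mu_1\ge\mu_2\ge\cdots$. Order the letters first by index and then by position. Charge each glued pair to its later edge, and each labeled edge to itself. Let $\kappa_i$ be the largest number of charged edges on a polygon with index $i$. Then $I+B\le\sum\mu_i\kappa_i$.

On such a polygon, each charged edge determines a letter of the $i$th relator from earlier data. So the probability that the first $h$ relators can be chosen is at most $\prod_{i\le h}2q^{Dn-\kappa_i}$. With overwhelming probability, therefore, every realized pattern satisfies
$$\sum_{i\le h}(\kappa_i-Dn)\le(N+1)\epsilon n\qquad\text{for all }h.$$
Multiply by $\mu_h-\mu_{h+1}$ and sum over $h$. This gives $\sum\mu_i\kappa_i-Dnf\le\mu_1(N+1)\epsilon n$, and $\mu_1\le f$.
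\end{proof}

\subsection{No shortcuts}

By \cite[Theorem 2 and Corollary 3]{Ollivier07}, with overwhelming probability every reduced diagram $\D$ over $G$ has at most $2|\partial\D|/((1-2D)n)$ cells, and the hyperbolicity constant of $G$ is at most $4n/(1-2D)$.

In a hyperbolic space, paths which are quasigeodesic on a large enough scale are globally quasigeodesic, with constants depending only on the local constants and the hyperbolicity constant \cite[Chapter 3, Theorem 1.4]{CDP}. Apply this to the Cayley graph of $G$ rescaled by $1/n$. We obtain $C_D$, depending only on $D$, with the following property: the words all of whose subwords $v$ of length at most $C_Dn$ satisfy $|v|_G\ge|v|/2$ are uniformly quasigeodesic in $G$.

\begin{proposition}\label{proposition:shortcuts}
There is $\epsilon_D>0$, depending only on $D$, such that if $(6\beta+10)/\tau\le\epsilon_D$ then with overwhelming probability $Y$ embeds quasi-isometrically in $G$.
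\end{proposition}
\begin{proof}
Let $v$ be a subword of $w(\gamma)$ of length at most $C_Dn$, where $\gamma$ is a geodesic in $Y$. We show that $|v|_G=|v|_{G_0}$. By Proposition~\ref{proposition:undistorted}, Lemma~\ref{lemma:cancellation} and the choice of $C_D$, this suffices.

Let $v'$ be a geodesic word for $v$ in $G$. Draw a reduced diagram $\D$ with $v$ as its upper path and $v'$ as its lower path. The number of cells is bounded in terms of $D$, and only the two endpoints of $v$ can have valence one. So the 1-skeleton is a union of a bounded number of arcs, along each of which the cell or path on either side does not change. Let $N=N(D)$ bound the numbers of cells and arcs, and choose $\epsilon_D$ with $D+(N+1)\epsilon_D<1/2$.

Let $\F$ be a nonempty set of new cells of $\D$. Let $I$ count the edges with a cell of $\F$ on both sides. Among the edges with a cell of $\F$ on exactly one side, let $B$ count those with an old cell or the upper path on the other side, and let $B'$ count the rest. Then $n|\F|=2I+B+B'$. Since $\D$ is reduced, $\F$ gives a realized pattern, and Lemma~\ref{lemma:patterns} says that $I+B<n|\F|/2$. Hence
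\begin{equation}\label{equation:boundary}
B<B'.
\end{equation}

We now modify the upper path without changing the element of $G_0$ that it represents. As long as one of its edges has an old cell on the inner side, delete that edge and cell, and reroute the path around the rest of the cell. When this stops, each edge of the upper path has either a new cell or no cell on its inner side. On its outer side, in the original diagram, it had an old cell or the original upper path.

An edge with no cell on its inner side is traversed a second time by the boundary of the remaining diagram. Suppose the second traversal also belongs to the upper path. Then the edge cuts off a subdiagram bounded entirely by the upper path. If this subdiagram had any new cells, they would form a set $\F$ with $B'=0$, contrary to \eqref{equation:boundary}. So its boundary is trivial in $G_0$, and we remove it together with the edge.

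Let $v''$ be the final upper path. Define $B$ and $B'$ using the set of all new cells of $\D$, taking both to be $0$ if there are none. Then $B'$ is the number of edges of $v'$ on new cells. Every edge of $v''$ is either counted by $B$, or is an edge of $v'$ lying on no new cell, and it is traversed only once by $v''$. So by \eqref{equation:boundary},
$$|v|_{G_0}\le|v''|\le B+(|v'|-B')\le|v'|=|v|_G .$$
The opposite inequality holds because $G$ is a quotient of $G_0$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{theorem}[Cone Embedding Theorem]\label{theorem:cone}
Let $Z$ be $\alpha$-admissible. With overwhelming probability $\Con(Z)$ embeds quasi-isometrically in a random group at any fixed density $0<D<1/2$. The same holds in the polynomial model of degree $K$, provided $\alpha<2+K$.
\end{theorem}
\begin{proof}
In the polynomial model put $\beta=1+K-4\delta$ and $\tau=\beta+\delta$. Take $\delta>0$ so small that $\beta\ge2\delta$ and $\beta-\delta>\alpha-1$.

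In the density model put $\beta=\alpha$ and $\delta=1/2$. Choose $\tau\ge\beta+1$ with $(6\beta+10)/\tau\le\epsilon_D$, and then put $K=2\tau$.

In both cases \eqref{equation:constants} holds and $\beta-\delta>\alpha-1$. Let $\Delta$ be given by the Thin Tower Theorem. The integer $P$ of \S\ref{section:labeling} is at most $n$ and tends to infinity with $n$. So for large $n$ there is a $P$-tower of valence at most $\Delta$ and width at most $n^{\beta-\delta}$, in whose telescope $Y$ the cone embeds quasi-isometrically. Label $Y$ by Proposition~\ref{proposition:labeling}, and apply Proposition~\ref{proposition:undistorted} or Proposition~\ref{proposition:shortcuts}.
\end{proof}

\begin{theorem}[2-Dimensional Groups Everywhere]\label{theorem:everywhere}
Fix $0<D<1/2$ and a finitely generated group $H$. If $H$ is hyperbolic and $\dim\partial H\le1$, then with overwhelming probability $H$ embeds quasi-isometrically in a random group at density $D$. Otherwise, with overwhelming probability, it does not.
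\end{theorem}
\begin{proof}
Elementary groups embed in any infinite hyperbolic group. A non-elementary hyperbolic group has finite conformal dimension, so Proposition~\ref{proposition:cone} and Theorem~\ref{theorem:cone} give the first assertion. Conversely, if $H$ embeds in $G$ then $H$ is hyperbolic and $\partial H$ embeds in $\partial G$, which has dimension at most $1$.
\end{proof}

\begin{theorem}[Threshold Theorem]\label{theorem:threshold}
Fix $K\ge0$ and a hyperbolic group $H$ with $\dim\partial H\le1$, and let $G$ be a random group in the polynomial model of degree $K$. With overwhelming probability, $H$ embeds quasi-isometrically in $G$ if $\Cdim\partial H<2+K$, and does not if $\Cdim\partial H>2+K$.
\end{theorem}
\begin{proof}
We may assume $H$ is non-elementary. If $\Cdim\partial H<2+K$, apply Proposition~\ref{proposition:cone} with some $\alpha<2+K$, and then Theorem~\ref{theorem:cone}.

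For the other direction, Mackay \cite{Mackay16} proves that $\Cdim\partial G\le2+K+o(1)$ with overwhelming probability. (His bound uses only the size and the small cancellation constant of the presentation, so it applies whether relators have length exactly $n$ or at most $n$.) A quasi-isometric embedding induces a quasisymmetric embedding of boundaries \cite[Theorem 6.5]{BS}, and passing to a subset does not increase Assouad dimension. So an embedding forces $\Cdim\partial H\le2+K+o(1)$.
\end{proof}

\section{Consequences}

\subsection{Kleinian groups and universal curves}

\begin{corollary}
Let $H$ be a convex cocompact subgroup of $\operatorname{Isom}(\mathbb H^3)$ of infinite covolume; for example, the fundamental group of a compact hyperbolic 3-manifold with nonempty totally geodesic boundary. In each of our models, including that of one-relator groups, $H$ embeds quasi-isometrically in a random group with overwhelming probability.
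\end{corollary}
\begin{proof}
If $H$ is non-elementary, its limit set is Ahlfors regular \cite{Sullivan}, of dimension less than $2$ \cite{Tukia}. So $\Cdim\partial H<2$ and $\dim\partial H\le1$.
\end{proof}

\begin{corollary}\label{corollary:menger}
Fix $0<D<1/2$. A compact metric space $Z$ embeds quasisymmetrically in the boundary of a random group at density $D$, with overwhelming probability, if and only if it is doubling and has Nagata dimension at most $1$.
\end{corollary}
\begin{proof}
A nonempty space with these properties is, after scaling, $\alpha$-admissible for some $\alpha$. Apply Theorem~\ref{theorem:cone} and pass to boundaries. Conversely, $\partial G$ has both properties, as in Proposition~\ref{proposition:cone}, and they are inherited by subsets and preserved by quasisymmetries.
\end{proof}

In particular, no fixed finitely generated group can distinguish one positive density from another by embedding quasi-isometrically. On the other hand, the conformal dimensions of Bourdon's buildings are dense in $(1,\infty)$ \cite{Bourdon}, so fixed groups do detect the degree $K$ of the polynomial model.

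\subsection{Questions}

We have not decided the case $\Cdim\partial H=2+K$ of the Threshold Theorem. Moreover, our proof requires $n$ to be large in terms of $H$, and so does not produce a single group in which all smaller ones embed. We end by asking whether there is one.

\begin{question}
Is there a hyperbolic group $G$ with Menger curve boundary such that every hyperbolic group $H$ with $\dim\partial H\le1$ and $\Cdim\partial H<\Cdim\partial G$ embeds quasi-isometrically in $G$?
\end{question}

\end{document}
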